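\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lw}{L^{3/2,\infty}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Large potentials in weak $L^{3/2}$]
{Dispersion for the wave equation with a large potential in weak $L^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
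We characterize the potentials in $\Lw(\R^3)$ for which the wave equation satisfies the optimal $L^\infty$ dispersive estimate: they are those for which the heat semigroup decays from $L^1$ to $L^\infty$ at the free rate. In particular the estimate holds for every nonnegative potential in $\Lw$, with no condition on its size, its Kato norm, its derivatives or its resonances. The proof rests on the absence of positive eigenvalues for large $\Lw$ potentials, and on a bound for the derivative of the resolvent which is averaged over the frequency.
\end{abstract}

\maketitle

\section{Introduction}

In three space dimensions, the solution of $\square u=0$ with data $u(0)=0$, $u_t(0)=f$ decays according to the \emph{dispersive estimate}
\begin{equation}\label{disp}
 \|u(t,\cdot)\|_{L^\infty}\le C\,t^{-1}\|f\|_{\dot B^1_{1,1}},\qquad t>0 .
\end{equation}
The Besov norm is $\sum_{j\in\Z}2^j\|\varphi_j(\sqrt{-\Delta})f\|_{L^1}$, where $\varphi_j=\varphi_0(2^{-j}\cdot)$ is a smooth partition of unity on $(0,\infty)$ with $\supp\varphi_0\subset[1/2,2]$. We ask for which real potentials $V$ the same estimate is satisfied by the solutions of
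\begin{equation}\label{wave}
 \square u+V(x)u=0,\qquad u(0,x)=0,\qquad u_t(0,x)=f(x).
\end{equation}

Rapidly decaying potentials were treated by Beals and Strauss \cite{BS} and by Yajima \cite{Y}. Georgiev and Visciglia \cite{GV} reached H\"older continuous potentials with $0\le V\le C(|x|^{2+\varepsilon}+|x|^{2-\varepsilon})^{-1}$. D'Ancona and Pierfelice \cite{DP} removed all smoothness and proved \eqref{disp} for a class of large potentials with finite \emph{Kato norm}
\[
 \|V\|_K=\sup_x\int_{\R^3}\frac{|V(y)|}{|x-y|}\,dy .
\]
They assumed that there are no resonances and that the negative part satisfies $\|V_-\|_K<2\pi$. Beceanu and Goldberg \cite{BG,BG2} later treated the closure of the bounded compactly supported functions in the Kato norm, under spectral assumptions and with bound states projected out. These results cover the Lorentz space $L^{3/2,1}$, and the finiteness of the Kato norm is essential to their proofs.

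The scale of critical Lorentz spaces ends with $\Lw$, which contains $a|x|^{-2}$. For this potential the estimate fails when $a<0$, and it was proved for radial data when $a\ge0$ \cite{PST}. Sharp results for large potentials of this strength have relied on exact homogeneity \cite{FFFP,DGZ} or, in the case of Strichartz estimates, on repulsivity conditions \cite{BPST,BM}. The spaces $L^{3/2,q}$, $1<q<\infty$, and $L^{3/2}$ in particular, were singled out as an open case in \cite{DP}.

We settle the question on the whole scale, by a necessary and sufficient condition. Our only standing hypothesis is the one which defines the operator.

\begin{definition}
A real potential $V\in\Lw(\R^3)$ is \emph{admissible} if there are $a>0$, $b\ge0$ such that
\begin{equation}\label{adm}
 \cE(v):=\int\big(|\nabla v|^2+V|v|^2\big)dx\ge a\|\nabla v\|_{L^2}^2-b\|v\|_{L^2}^2,\qquad v\in H^1 .
\end{equation}
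\end{definition}

Since $\int|V||v|^2\le C\|V\|_{\Lw}\|\nabla v\|_{L^2}^2$, this says exactly that $\cE$ is semibounded and closed on $H^1$. We write $H=-\Delta+V$ for the associated selfadjoint operator. The solution of \eqref{wave} is $S(t)f$, where $S(t)=\sin(t\sqrt H)/\sqrt H$, and \eqref{disp} is understood for all $f\in L^2\cap\dot B^1_{1,1}$.

\begin{theorem}\label{main}
Let $V$ be admissible. The solutions of \eqref{wave} satisfy the dispersive estimate \eqref{disp} if and only if, for some $A>0$,
\begin{equation}\label{heat}
 \|e^{-tH}\|_{L^1\to L^\infty}\le A\,t^{-3/2}\qquad\text{for all }t>0 .
\end{equation}
In that case the constant in \eqref{disp} depends only on $A$ and $\|V\|_{\Lw}$. Moreover, for every $\chi\in C_0^\infty(1/4,4)$,
\begin{equation}\label{local}
 \|e^{it\sqrt H}\chi(2^{-j}\sqrt H)\|_{L^1\to L^\infty}\le C\,2^{2j}|t|^{-1},\qquad j\in\Z,\ t\neq0 .
\end{equation}
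\end{theorem}

Bounds like \eqref{heat} appear in \cite{DP} as a tool for comparing Besov norms. Theorem \ref{main} shows that they decide the matter. One consequence is that dispersion is a \emph{monotone} property in $\Lw$: if it holds for $V$, it holds for every larger potential in this space, because the heat kernel decreases when the potential increases. Condition \eqref{heat} is also easy to test.

\begin{corollary}\label{sign}
Let $V\in\Lw(\R^3)$ be real, and consider the condition
\begin{equation}\label{neg}
 \|V_-\|_K<\infty,\qquad \int V_-|v|^2\le\theta\int|\nabla v|^2\quad\text{for some $\theta<1$ and all $v\in H^1$}.
\end{equation}

i) If \eqref{neg} holds, then $V$ is admissible and \eqref{disp} holds. This applies when $\|V_-\|_K<4\pi$, and in particular to every $V\ge0$.

ii) If $V\le0$ is admissible, then \eqref{neg} is also necessary for \eqref{disp}.
\end{corollary}

Some remarks on these statements are in order.

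\begin{remark}
The answer to the question of \cite{DP} thus depends on the sign. For $1<q\le\infty$, the estimate holds for all nonnegative $V\in L^{3/2,q}$. It fails, for every small $\varepsilon>0$, for the smooth potential
\[
 V=-\frac{\varepsilon}{(1+|x|^2)\log(2+|x|^2)},
\]
which belongs to all these spaces. Part i) includes the endpoint $\varepsilon=0$ of \cite{GV}, and more generally any measurable $V$ with $0\le V\le C\sum_{i=1}^N|x-x_i|^{-2}$.
\end{remark}

\begin{remark}\label{sharp}
The size restriction cannot be relaxed by any unbounded factor. Given a positive function $\Theta(r)\uparrow\infty$, there is a bounded potential with $0\le V\le\Theta(|x|)|x|^{-2}$ for which \eqref{disp} is false, although \eqref{heat} is true; see Section \ref{sec.end}. For a related example with a local singularity see Duyckaerts \cite{D}. On the other hand, $\Lw$ does not contain all potentials of finite Kato norm, and we do not consider estimates with bound states projected out.
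\end{remark}

\begin{remark}
Condition \eqref{heat} says nothing directly about positive energies, so we have to prove that they carry no eigenvalue or resonance. This is true for all admissible potentials.

\begin{theorem}\label{absence}
Let $V$ be admissible and $\lambda>0$. Suppose that $u\in H^1_{loc}\cap L^4$ solves $-\Delta u+Vu=\lambda^2u$ in $\R^3$ and that
\begin{equation}\label{rellich}
 \lim_{\rho\to\infty}\frac1\rho\int_{|x|<\rho}|u|^2dx=0 .
\end{equation}
Then $u=0$. In particular $H$ has no positive eigenvalues.
\end{theorem}

The closest results are those of Ionescu and Jerison \cite{IJ} and of Koch and Tataru \cite{KoT}, which include $V\in L^{3/2}$. They absorb the potential in a Carleman estimate, using its smallness on small sets. A potential in $\Lw$ need not be small on any open set. Strong unique continuation holds for small $\Lw$ potentials (Stein's appendix to \cite{JK}) and fails for large ones \cite{W2}. We use instead that, at each fixed scale, $V$ is large on a bounded number of cubes only.
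\end{remark}

\begin{remark}
Our bounds also give global Strichartz estimates without any repulsivity assumption.

\begin{corollary}\label{strich}
Let $V$ be admissible and satisfy \eqref{heat}. For $2\le p\le\infty$, $2\le q<\infty$, $\frac1p+\frac1q\le\frac12$ and $s=\frac32-\frac3q-\frac1p$,
\[
 \|e^{it\sqrt H}f\|_{L^p_tL^q_x}\le C\|H^{s/2}f\|_{L^2},\qquad
 \|e^{-itH}f\|_{L^2_tL^6_x}\le C\|f\|_{L^2}.
\]
\end{corollary}
\end{remark}

\begin{remark}
As in \cite{GV,DP}, the decay comes from one integration by parts in the spectral formula, and as in \cite{DP} we stay off the real axis. In \cite{DP} the derivative of the resolvent is bounded from $L^1$ to $L^\infty$ at each frequency, and this is where the Kato norm enters. We bound only the integral over the frequency of each matrix element. The part of $V$ of height $4^{-k}$ then gains a negative power of $2^k$, which removes the logarithmic divergence of the Kato integral.
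\end{remark}

Section \ref{sec.free} collects estimates for the free operator. Section \ref{sec.pert} studies condition \eqref{heat} and proves that it is necessary. Theorem \ref{absence} is proved in Section \ref{sec.abs}, and the resolvent bounds in Section \ref{sec.res}. Section \ref{sec.end} completes the proofs of Theorem \ref{main} and its corollaries.

\section{Estimates for the free operator}\label{sec.free}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$ and $B_\rho=\{|x|<\rho\}$. For $\im\zeta\ge0$, let $R_0(\zeta)$ be the convolution with $e^{i\zeta|x|}/(4\pi|x|)$. It equals $(-\Delta-\zeta^2)^{-1}$ when $\im\zeta>0$. We put $I=R_0(0)$. Throughout the paper
\[
 P=\Delta+E,\qquad 0\le E\le1 .
\]

The first lemma lists known results.

\begin{lemma}\label{known}
i) \cite{KRS,Gu} For $\im\zeta\ge0$, $\zeta\ne0$ and $3<p\le6$,
\[
 \|R_0(\zeta)g\|_4\le C|\zeta|^{-1/2}\|g\|_{4/3},\qquad
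 \|R_0(\zeta)g\|_p\le C_p|\zeta|^{1/2-3/p}\|g\|_{6/5}.
\]

ii) \cite{IS} For $\lambda>0$ and $\rho\ge1$, $\|R_0(\lambda)g\|_{L^2(B_\rho)}\le C_\lambda\rho^{1/2}\|g\|_{4/3}$.

iii) \cite{IS} Let $\mu=(1+|x|^2)^N(1+\varepsilon|x|^2)^{-N}$, with $N\ge0$ and $0<\varepsilon\le1$. If $w$ and all its derivatives belong to $L^4$ and satisfy \eqref{rellich}, then
\[
 \|\mu w\|_4\le C_N\|\mu(\Delta+1)w\|_{4/3}.
\]

iv) (H\"ormander; see \cite[Chapter 7]{Z}) Let $\Phi$ be smooth and real on $\overline{B_\sigma}$, with $\nabla\Phi\neq0$. Assume that $\Phi''(\xi,\xi)+\Phi''(\nabla\Phi,\nabla\Phi)>0$ whenever $\xi\perp\nabla\Phi$ and $|\xi|^2=|\nabla\Phi|^2+E$. Then for large $\rho$, with $\phi(x)=\rho\Phi(x/\rho)$,
\[
 \|e^\phi w\|_2\le C\rho^{1/2}\|e^\phi Pw\|_2,\qquad w\in C_0^\infty(B_{\sigma\rho}).
\]
\end{lemma}

For $g\in C_0^\infty$ and $\lambda>0$, the behaviour of the kernel at infinity gives
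\begin{equation}\label{far}
 \lim_{\rho\to\infty}\frac1\rho\int_{B_\rho}|R_0(\lambda)g|^2dx=\frac1\lambda\im\int \bar g\,R_0(\lambda)g\,dx ,
\end{equation}
both sides being equal to $(4\pi)^{-2}\int_{S^2}|\hat g(\lambda\omega)|^2d\omega$. By i) and ii) this identity extends to all $g\in L^{4/3}$.

We shall need Carleman estimates of the form
\begin{equation}\label{carl}
 \|e^\phi w\|_4\le C\|e^\phi Pw\|_{4/3}
\end{equation}
for several weights. Put $P_\phi=e^\phi Pe^{-\phi}$, and write $P_k$ when $\phi=k\cdot x$. We start from linear weights, following the method of \cite{KRS}.

\begin{lemma}\label{param}
Let $K^{-1}\le E+|k|^2\le K$ and $\Lambda\ge1$. There are Fourier multipliers $G$ and $\Sigma$, with $\Sigma$ unitary on $L^2$, such that $P_kG=GP_k=1-i\Lambda^{-1}G\Sigma$ and
\[
 \|G\|_{L^{4/3}\to L^4}\le C,\qquad \|G\|_{L^{4/3}\to H^1}+\|G\|_{H^{-1}\to L^4}\le C\Lambda^{1/2},
\]
where $C=C(K)$. In particular \eqref{carl} holds for $\phi=k\cdot x$ whenever $e^\phi w$ is a Schwartz function.
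\end{lemma}

\begin{proof}
The symbol of $P_k$ is $s+ib$, with $s=E+|k|^2-|\xi|^2$ and $b=-2k\cdot\xi$. Let $\Sigma=1$ where $b\ge0$ and $\Sigma=-1$ elsewhere, and let $G$ have symbol
\[
 m=(s+ib+i\Sigma/\Lambda)^{-1}.
\]
By Lemma \ref{known} i), the multipliers $(s\pm i\beta)^{-1}$ are bounded from $L^{4/3}$ to $L^4$ uniformly in $\beta>0$. Taking imaginary parts, we get
\begin{equation}\label{ST}
 \int\frac{\beta}{s^2+\beta^2}|\hat f|^2d\xi\le C\|f\|_{4/3}^2 .
\end{equation}
We have $(1+|\xi|^2)|m|^2\le C(s^2+\Lambda^{-2})^{-1}+C(1+|\xi|^2)^{-1}$ and $L^{4/3}\subset H^{-1}$. This gives the bound from $L^{4/3}$ to $H^1$ for $G$ and $G^*$, and the bound from $H^{-1}$ to $L^4$ by duality.

Now cut the frequency space into slabs $S$ on which $\Sigma$ is constant and either $\Lambda|b|<1$ (put $j=0$) or $2^{j-1}\le\Lambda|b|<2^j$, $j\ge1$. On such a slab, with $\beta=2^j/\Lambda$,
\[
 |m-(s+i\Sigma\beta)^{-1}|\le C\beta(s^2+\beta^2)^{-1}.
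\]
Let $f_S$ be the Fourier projection of $f$ on $S$. By \eqref{ST} and the Cauchy--Schwarz inequality, $|(Gf_S,g_S)|\le C\|f_S\|_{4/3}\|g_S\|_{4/3}$. The one dimensional Littlewood--Paley theorem gives $\sum_S\|f_S\|^2_{4/3}\le C\|f\|_{4/3}^2$, and so $G$ is bounded from $L^{4/3}$ to $L^4$. For the last claim, let $\Lambda\to\infty$ in $v=GP_kv+i\Lambda^{-1}G\Sigma v$.
\end{proof}

A general weight is almost linear on suitable balls, and an $L^2$ estimate allows one to glue the local bounds. This device is familiar from the work of Koch and Tataru; see \cite{KoT}.

\begin{lemma}\label{transfer}
Let $\phi$ be smooth and real on an open set $\Omega$, and let $\Lambda\ge1$ be a function on $\Omega$ with Lipschitz constant at most $K$. Assume that
\[
 K^{-1}\le E+|\nabla\phi|^2\le K,\qquad|\nabla^2\phi|\le K\Lambda^{-2},
\]
and that
\begin{equation}\label{L2}
 \|\Lambda^{-1/2}e^\phi w\|_2\le K\|\Lambda^{1/2}e^\phi Pw\|_2,\qquad w\in C_0^\infty(\Omega).
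\end{equation}
Then \eqref{carl} holds, with $C=C(K)$, for all $w\in C_0^\infty(\Omega)$ such that $B(x,\Lambda(x))\subset\Omega$ for every $x\in\supp w$.
\end{lemma}

\begin{proof}
Put $v=e^\phi w$ and $f=P_\phi v$. Cover $\supp w$ with finitely many balls $B_i=B(x_i,c\Lambda_i)$, where $x_i\in\supp w$ and $\Lambda_i=\Lambda(x_i)$. For $c=c(K)$ small, we can arrange that the balls $3B_i$ lie in $\Omega$ and have bounded overlap, and that $\Lambda\simeq\Lambda_i$ on $3B_i$. Take $\chi_i\in C_0^\infty(2B_i)$ with $\sum\chi_i=1$ on $\supp w$, and $\tilde\chi_i\in C_0^\infty(3B_i)$ equal to $1$ on $2B_i$, all with derivatives of order $n$ of size $O(\Lambda_i^{-n})$. Let $G_i$ be given by Lemma \ref{param} for $k_i=\nabla\phi(x_i)$ and $\Lambda_i$.

On $3B_i$ we have $\nabla\phi-k_i=O(\Lambda_i^{-1})$. Hence the first order operators $P_\phi\tilde\chi_i-\tilde\chi_iP_{k_i}$ and $P_{k_i}\chi_i-\chi_iP_\phi$ have norm $O(\Lambda_i^{-1})$, both from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$. It follows that $v_1=\sum\tilde\chi_iG_i(\chi_if)\in C_0^\infty(\Omega)$ satisfies
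\[
 \|\Lambda^{-1/2}v_1\|_2^2+\|\Lambda^{1/2}(P_\phi v_1-f)\|_2^2\le C\sum_i\|\chi_if\|_{4/3}^2\le C\|f\|_{4/3}^2 .
\]
Applying \eqref{L2} to $e^{-\phi}(v-v_1)$ we find $\|\Lambda^{-1/2}v\|_2\le C\|f\|_{4/3}$. Next, applying $G_i$ to $P_{k_i}(\chi_iv)$ we find
\[
 \|\chi_iv\|_4\le C\|\chi_if\|_{4/3}+C\Lambda_i^{-1/2}\|v\|_{L^2(2B_i)} .
\]
It remains to take the $\ell^4$ norm in $i$.
\end{proof}

\section{The perturbed operator and its heat kernel}\label{sec.pert}

For $j\in\Z^3$, let $Q_j$ and $Q_j^*$ be the cubes centred at $j$ with sides $1$ and $3$. The norm of $f$ in $\ell^pL^r$ is the $\ell^p$ norm of the sequence $\|f\|_{L^r(Q_j)}$. Splitting $V$ at height one, we see that $\Lw\subset L^r+L^p$ for $r<3/2<p$. Therefore
\begin{equation}\label{amalg}
 \|V\|_{\ell^pL^r}\le C\|V\|_{\Lw},\qquad 1\le r<3/2<p .
\end{equation}

Suppose that $V$ is admissible and that $u\in H^1_{loc}$ solves $(-\Delta+V-z)u=f$, with $|z|\le20$. For a real cutoff $\chi$ we have $\cE(\chi u)=\re\int\chi^2(zu+f)\bar u+\int|\nabla\chi|^2|u|^2$. Then \eqref{adm} gives
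\begin{equation}\label{cacc}
 \|u\|_{H^1(Q_j)}\le C(a,b)\big(\|u\|_{L^2(Q_j^*)}+\|f\|_{L^2(Q_j^*)}\big).
\end{equation}

When $H\ge0$, the inequality $\re\cE(v,e^{2\xi}v)\ge-\||\nabla\xi|e^\xi v\|_2^2$, valid for bounded Lipschitz $\xi$, yields in the usual way the Davies--Gaffney estimate
\[
 \|\one_Fe^{-tH}\one_{F'}\|_{L^2\to L^2}\le e^{-\operatorname{dist}(F,F')^2/4t}.
\]
We use two of its consequences, for which see \cite{CS}. First, $S(t)$ enlarges supports by at most $|t|$. Second, \eqref{heat} improves to the Gaussian bound
\begin{equation}\label{gauss}
 |e^{-tH}(x,y)|\le CA\,t^{-3/2}e^{-|x-y|^2/5t}.
\end{equation}

Let $\cP_A$ be the set of admissible potentials which satisfy \eqref{heat} and $\|V\|_{\Lw}\le A$. It is invariant under $V\mapsto r^2V(x_0+r\,\cdot)$.

\begin{lemma}\label{coerc}
Let $V\in\cP_A$. With constants depending only on $A$:

i) $\cE(v)\ge c\|\nabla v\|_2^2$ for all $v\in H^1$;

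ii) if $u\in D(H)$, $|z|\le20$ and $(H-z)u=f$, then
\begin{equation}\label{sub}
 |u|\le C\,\frac{e^{-c|x|}}{|x|}*(|u|+|f|),
\end{equation}
and hence $\|u\|_{\ell^pL^\infty}\le C\|u\|_{\ell^pL^2}+C\|f\|_{\ell^pL^2}$ for $1\le p\le\infty$.
\end{lemma}

\begin{proof}
For $f\in L^1\cap L^2$ we have $(e^{-tH}f,f)\to0$ as $t\to\infty$. Thus $H\ge0$ and $\ker H=0$. Put $v_j=\one_{(2^{j-1},2^j]}(\sqrt H)v$. By \eqref{heat}, $\|v_j\|_\infty\le C2^{3j/2}\|v_j\|_2$. The set $F_k=\{4^k<|V|\le4^{k+1}\}$ has measure at most $C2^{-3k}$, so that
\[
 2^k\|v\|_{L^2(F_k)}\le C\sum_j2^k\min\big(1,2^{3(j-k)/2}\big)\|v_j\|_2\le C\sum_j2^{-|j-k|/2}\,2^j\|v_j\|_2 .
\]
Squaring and summing over $k\in\Z$ gives $\int|V||v|^2\le C\cE(v)$, which implies i). For ii), write $u=(H+1)^{-1}((z+1)u+f)$ and bound the kernel of $(H+1)^{-1}$ by means of \eqref{gauss}. The kernel in \eqref{sub} belongs to $\ell^1L^2$.
\end{proof}

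We can already prove one half of Theorem \ref{main}.

\begin{proposition}\label{nec}
If $V$ is admissible and \eqref{disp} holds, then \eqref{heat} holds.
\end{proposition}

\begin{proof}
For $f\in C_0^\infty$, \eqref{disp} implies that $(S(t)f,f)\to0$. Any spectral mass of $f$ on $(-\infty,0)$ would contribute an exponentially growing term, while the rest is $O(t)$. Hence $H\ge0$.

Fix a nonzero $\alpha\in C_0^\infty(0,1)$ with $\alpha\ge0$, and put $\psi(s)=\int\alpha(t)s^{-1}\sin(ts)\,dt$. This function decreases rapidly and is positive on $[0,1]$. The operator
\[
 \Psi_r=\psi(r\sqrt H)=r^{-1}\int\alpha(t)S(rt)\,dt
\]
enlarges supports by at most $r$. By \eqref{disp},
\[
 \|\Psi_rg\|_\infty\le Cr^{-2}\|g\|_{\dot B^1_{1,1}}\le Cr^{-2}\|g\|_1^{1/2}\|\Delta g\|_1^{1/2}.
\]

Let $M(r)=r^{3/2}\|\Psi_r^2\|_{L^2\to L^\infty}$. By finite speed of propagation, it suffices to test $\Psi_r^2$ on functions $f$ with $\|f\|_2=1$ supported in a ball of radius $3r$. Then $g=\Psi_rf$ is supported in a ball $B$ of radius $4r$. Moreover $\|g\|_1\le Cr^{3/2}$ and $\|\Delta g\|_1\le Cr^{-1/2}+\|Vg\|_1$. Thus
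\begin{equation}\label{M}
 M(r)\le C\sup_f\big(1+r^{1/2}\|Vg\|_1\big)^{1/2}.
\end{equation}

We use \eqref{M} twice. By \eqref{adm}, $\|Vg\|_1\le\|V\|_{L^{6/5}(B)}\|g\|_6\le Cr^{1/2}(r^{-1}+1)$. Hence $M_\rho=\sup_{r\le\rho}M(r)$ is finite for each $\rho$. Since $\psi>0$ on $[0,1]$,
\begin{equation}\label{proj}
 \|\one_{[0,1/r]}(\sqrt H)\|_{L^2\to L^\infty}\le CM_\rho\,r^{-3/2},\qquad r\le\rho .
\end{equation}
A dyadic decomposition of $\psi$ now gives $\|g\|_\infty\le CM_\rho r^{-3/2}$ for $r\le\rho$. As $\int_B|V|\le Cr$, \eqref{M} yields $M_\rho\le C(1+M_\rho)^{1/2}$. So $M_\rho$ is bounded independently of $\rho$. Finally, \eqref{proj} and a dyadic decomposition give $\|e^{-tH}\|_{L^2\to L^\infty}\le Ct^{-3/4}$, and \eqref{heat} follows by duality and the semigroup property.
\end{proof}

\section{Absence of positive eigenvalues}\label{sec.abs}

In this section we prove Theorem \ref{absence}. We first show that $u$ decays faster than any exponential. We then use weights $e^{k\cdot x}$ with $|k|$ large, for which only a bounded number of small cubes obstruct the Carleman estimate. One of these cubes dominates for a whole ball of vectors $k$, and a blow-up at this cube produces a decaying solution of zero energy, which \eqref{adm} forbids. Letting the linear weight vary over an open set is an idea of Wolff \cite{W1}, and the study of the set of decay rates is in the spirit of Froese and Herbst \cite{FH}.

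Put $Y=\ell^4L^2$. Let $F$ be the product of $-\cos(\sqrt E|x|)/(4\pi|x|)$ with a fixed cutoff which is supported in $B_1$ and equal to $1$ near the origin. Then $F\in L^2$ and $PF=\delta_0-\eta$ with $\eta\in C_0^\infty(B_1)$, uniformly in $E$. Every distribution $v$ satisfies
\begin{equation}\label{moll}
 v=\eta*v+F*Pv .
\end{equation}

\begin{lemma}\label{absorb}
Let $V$ be admissible and $K\ge1$. There are a constant $C$, depending only on $K,a,b$ and $\|V\|_{\Lw}$, and a set $J\subset\Z^3$ with at most $C$ elements, for which the following holds.

Let $u\in H^1_{loc}$ solve $Pu=Vu$. Let $\chi$ be smooth with $\|\chi\|_{C^2}\le K$, and let $|\nabla\phi|\le K$ within distance $10$ of $\supp\chi$. Assume that $e^\phi\chi u\in Y$, and that $w=\eta*(\chi u)$ satisfies \eqref{carl} with constant $K$. Then
\begin{equation}\label{abs}
 \|e^\phi\chi u\|_Y\le C\sum_{j\in J\cup J_\chi}e^{\phi(j)}\|u\|_{L^2(Q_j^*)}.
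\end{equation}
Here $J_\chi$ is the set of $j$ such that $\chi\not\equiv1$ on $Q^*_j$, and the sum is restricted to the cubes $Q_j$ which meet $\supp\chi$.
\end{lemma}

\begin{proof}
The weight $e^\phi$ changes by a bounded factor over bounded distances. So \eqref{moll} and \eqref{carl} give
\[
 \|e^\phi\chi u\|_Y\le C\|e^\phi P(\chi u)\|_{\ell^{4/3}L^1}.
\]
Put $\nu_j=\|V\|_{L^{4/3}(Q_j)}$. By \eqref{amalg} this sequence is bounded in $\ell^{12/7}$. By \eqref{cacc} and the embedding $H^1\subset L^4$, we have $\|P(\chi u)\|_{L^1(Q_j)}\le C\|u\|_{L^2(Q_j^*)}$ for all $j$, and
\[
 \|P(\chi u)\|_{L^1(Q_j)}\le C\nu_j\|\chi u\|_{L^2(Q_j^*)}\qquad\text{for }j\notin J_\chi .
\]
The set $J=\{j:\nu_j>\theta\}$ has at most $C\theta^{-12/7}$ elements. Outside $J$, the $\ell^2$ norm of $\nu$ is at most $C\theta^{1/7}$. By H\"older's inequality, the cubes outside $J\cup J_\chi$ contribute at most $C\theta^{1/7}\|e^\phi\chi u\|_Y$. This term is absorbed when $\theta$ is small.
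\end{proof}

The set of decay rates
\[
 \cK(u)=\{k\in\R^3:\ e^{k\cdot x}u\in Y\}
\]
is convex. In the next lemma it is not assumed to contain the origin, so that a priori $u$ may grow exponentially in a cone.

\begin{lemma}\label{extend}
Let $V$ be admissible and let $u\in H^1_{loc}$ solve $Pu=Vu$. If $\cK(u)$ has an interior point, then $\cK(u)=\R^3$.
\end{lemma}

\begin{proof}
Suppose not. Then $\cK(u)$ has a boundary point other than the origin. Take an interior point $k_0$ close to it, and let $B(k_0,\delta)$ be the largest open ball centred at $k_0$ and contained in $\cK(u)$. This ball touches the boundary at a point $k_*=k_0+\delta\omega\ne0$, with $|\omega|=1$. Using finitely many vectors in the ball, we see that
\begin{equation}\label{apriori}
 e^{k_0\cdot x+\delta'|x|}u\in Y\qquad\text{for every }\delta'<\delta .
\end{equation}

Let $M=2+4|k_*|^{-2}$. For $\sigma>0$ small and $\varepsilon=\sigma/8$, put
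\[
 \Phi(x)=(k_*+\varepsilon\omega)\cdot x+M|x|^2-(M+1)(\omega\cdot x)^2 .
\]
We choose $\sigma$ so that $2(M+1)\sigma\le\delta$ and $|\nabla\Phi|\ge|k_*|/2$ on $\overline{B_\sigma}$. If $\xi\perp\nabla\Phi$ and $|\xi|^2=|\nabla\Phi|^2+E$, then $(\omega\cdot\xi)^2+(\omega\cdot\nabla\Phi)^2\le|\xi|^2$. Therefore
\[
 \tfrac12\big(\Phi''(\xi,\xi)+\Phi''(\nabla\Phi,\nabla\Phi)\big)\ge(M-1)|\nabla\Phi|^2-E>0 .
\]
We apply Lemma \ref{known} iv), and then Lemma \ref{transfer} with $\Omega=B_{\sigma\rho}$ and $\Lambda=\rho^{1/2}$. We obtain \eqref{carl} for $\phi_\rho=\rho\Phi(\cdot/\rho)$ and $w\in C_0^\infty(B_{3\sigma\rho/4})$, uniformly for large $\rho$.

Now use Lemma \ref{absorb}, with a cutoff $\chi$ equal to $1$ on $B_{\sigma\rho/3}$ and supported in $B_{\sigma\rho/2}$. The indices of $J_\chi$ which occur in \eqref{abs} satisfy $\sigma/4\le|j/\rho|\le\sigma$. Since $|x|^2-(\omega\cdot x)^2\le2|x|(|x|-\omega\cdot x)$, for $\sigma/4\le|x|\le\sigma$ we have
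\begin{align*}
 \Phi(x)-k_0\cdot x-\delta|x|
 &\le\big(2(M+1)|x|-\delta\big)(|x|-\omega\cdot x)+\varepsilon|x|-|x|^2\\
 &\le-\sigma^2/32 .
\end{align*}
By \eqref{apriori}, the contribution of these indices tends to zero exponentially as $\rho\to\infty$. The set $J$ does not depend on $\rho$, and $\phi_\rho\to(k_*+\varepsilon\omega)\cdot x$ locally uniformly. Fatou's lemma gives $k_*+\varepsilon\omega\in\cK(u)$. By convexity $k_*$ is then an interior point, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absence}]
After a dilation, $\lambda=1$ and $Pu=Vu$ with $E=1$.

\textsc{Step 1:} $u$ decays faster than any power. Let $e^\phi=\mu$ be the weight of Lemma \ref{known} iii). It is bounded, and $|\nabla\phi|\le2N$. That lemma applies to $w=\eta*u$. Lemma \ref{absorb} with $\chi=1$ then bounds $\|\mu u\|_Y$ uniformly in $\varepsilon$. Hence $(1+|x|^2)^Nu\in Y$ for all $N$.

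\textsc{Step 2:} $\cK(u)=\R^3$. For $r=|x|>4$ and $0<\varepsilon\le1$, put
\[
 \psi(r)=\frac{r}{20(1+\varepsilon r)} .
\]
Then $0<\psi'\le1/20$, $0\le-r\psi''\le2\psi'$ and $0\le r^2\psi'''\le6\psi'$. Given $w\in C_0^\infty(\{r>4\})$, the functions $v=re^\psi w$ and $g=re^\psi Pw$ satisfy
\[
 g=v_{rr}-2\psi'v_r+\beta v+r^{-2}\Delta_{S^2}v,\qquad\beta=1+\psi'^2-\psi'' ,
\]
and $(r\beta)'\ge1/2$. Multiply by $-2r\bar v_r$, take the real part, and integrate with respect to $dr\,d\omega$:
\[
 \iint\Big((1+4r\psi')|v_r|^2+(r\beta)'|v|^2+r^{-2}|\nabla_{S^2}v|^2\Big)=-2\re\iint rg\bar v_r .
\]
By the Cauchy--Schwarz inequality,
\[
 \|e^\psi w\|_2\le C\|\Lambda e^\psi Pw\|_2,\qquad\Lambda=\frac{r}{2\sqrt{1+4r\psi'}} .
\]
This is \eqref{L2} for $\phi=\psi+\frac12\log\Lambda$. We have $1\le\Lambda\le r/2$ and $r|(\log\Lambda)'|+r^2|(\log\Lambda)''|\le C$. Also
\[
 |\nabla^2\phi|\le C(\psi'/r+r^{-2})\le C\Lambda^{-2}.
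\]
So Lemma \ref{transfer} gives \eqref{carl}, uniformly in $\varepsilon$, for test functions supported in $\{r>8\}$. Since $e^\phi\le C_\varepsilon r^{1/2}$, the estimate extends to Schwartz functions with such a support.

By Step 1 we may apply Lemma \ref{absorb}, with $\chi=0$ on $B_{20}$ and $\chi=1$ outside $B_{21}$. The right side of \eqref{abs} stays bounded as $\varepsilon\to0$, and so $e^{|x|/20}u\in Y$. Lemma \ref{extend} now shows that $\cK(u)=\R^3$.

\textsc{Step 3:} Selection of a cube. Suppose that $u\neq0$. For $n\ge1$ put $u_n=u(\cdot/n)$ and $V_n=n^{-2}V(\cdot/n)$. Then $(\Delta+n^{-2})u_n=V_nu_n$. The potential $V_n$ has the same $\Lw$ norm as $V$, and satisfies \eqref{adm} with constants $a$ and $bn^{-2}$.

Fix a ball $\mathcal B\subset\{2\le|k|\le4\}$. By Step 2, $e^{k\cdot x}(\eta*u_n)$ is a Schwartz function. Lemmas \ref{param} and \ref{absorb} give sets $J_n$ with at most $C$ elements such that
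\[
 \|e^{k\cdot x}u_n\|_Y\le C\max_{j\in J_n}e^{k\cdot j}m_{n,j},\qquad m_{n,j}=\|u_n\|_{L^2(Q_j^*)},
\]
for all $k\in\mathcal B$, with $C$ independent of $n$ and $k$. We discard the indices with $m_{n,j}=0$. For each remaining $j$, the set of $k\in\mathcal B$ for which the maximum is attained at $j$ is defined by affine inequalities, so it is convex. One of these sets, with index $j_n$, has measure at least $|\mathcal B|/C$. Being convex and contained in $\mathcal B$, it contains a ball $B(k_n,\delta)$ with $\delta>0$ independent of $n$. Thus $U_n=u_n(j_n+\cdot)/m_{n,j_n}$ satisfies
\[
 \|U_n\|_{L^2(Q_0^*)}=1,\qquad\|e^{k\cdot x}U_n\|_Y\le C\quad\text{for }k\in B(k_n,\delta).
\]

\textsc{Step 4:} Passage to the limit. By \eqref{cacc}, $U_n$ is bounded in $H^1_{loc}$. Along a subsequence, $k_n\to k_\infty$, $U_n\to U$ in $L^4_{loc}$, and $V_n(j_n+\cdot)\to W$ in the weak$^*$ topology of $\Lw$. Then $U\ne0$, $\Delta U=WU$, and $B(k_\infty,\delta)\subset\cK(U)$. Passing to the limit in \eqref{adm} for test functions, we also get
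\begin{equation}\label{limco}
 \int\big(|\nabla v|^2+W|v|^2\big)\ge a\|\nabla v\|_2^2,\qquad v\in H^1 .
\end{equation}
Lemma \ref{extend} with $E=0$ gives $\cK(U)=\R^3$. In particular $U\in L^2$, and $U\in H^1$ by \eqref{cacc}. For $v=U$ the left side of \eqref{limco} vanishes. Hence $U=0$, a contradiction.
\end{proof}

\section{Resolvent estimates for the perturbed operator}\label{sec.res}

In this section $V\in\cP_A$, and the constants depend on $V$ only through $A$. Because $\cP_A$ is invariant under dilations, it is enough to work at frequencies of order one. We put
\[
 R(\zeta)=(H-\zeta^2)^{-1},\qquad\zeta\in D=\{\lambda+i\varepsilon:\ 1/4\le\lambda\le4,\ 0<\varepsilon\le1\},
\]
and we use the bilinear pairing $\langle f,h\rangle=\int fh\,dx$. The central estimate of the paper is the following.

\begin{proposition}\label{key}
For $f,h\in\ell^1L^2$ and $0<\varepsilon\le1$,
\[
 \int_{1/4}^4\big|\partial_\lambda\langle R(\lambda+i\varepsilon)f,h\rangle\big|\,d\lambda\le C\|f\|_{\ell^1L^2}\|h\|_{\ell^1L^2}.
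\]
\end{proposition}

Its proof requires two lemmas. The first is a bound for the resolvent itself, uniform on $\cP_A$.

\begin{lemma}\label{lap}
For $\zeta\in D$ and $3<p\le6$,
\begin{equation}\label{res}
 \|R(\zeta)f\|_{\ell^4L^\infty}\le C\|f\|_{\ell^{4/3}L^2},\qquad
 \|R(\zeta)f\|_{\ell^pL^\infty}\le C_p\|f\|_{\ell^1L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $u=R(\zeta)f$ belongs to $\ell^2L^\infty$ by Lemma \ref{coerc}, and
\begin{equation}\label{ident}
 u=R_0(\zeta)(f-Vu).
\end{equation}
Suppose that the first estimate is false. Then there are $V_n\in\cP_A$, $\zeta_n\in D$, and $f_n\to0$ in $\ell^{4/3}L^2$, such that the corresponding solutions satisfy $\|u_n\|_{\ell^4L^\infty}=1$. By Lemma \ref{coerc}, Lemma \ref{known} i) and \eqref{amalg},
\begin{align*}
 1\le C\|V_nu_n\|_{4/3}+o(1)&\le C\|V_n\|_{\ell^{12/7}L^{4/3}}\|u_n\|_{\ell^6L^\infty}+o(1)\\
 &\le C\|u_n\|_\infty^{1/3}+o(1).
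\end{align*}
After a translation, $\|u_n\|_{L^\infty(Q_0)}\ge c>0$. By \eqref{sub}, the $L^2$ norm of $u_n$ on some fixed ball is then bounded below.

The sequence $u_n$ is bounded in $L^\infty$, and in $H^1_{loc}$ by Lemma \ref{coerc} i) and \eqref{cacc}. Along a subsequence, $u_n\to u\neq0$ in $L^s_{loc}$ for all $s<\infty$, $\zeta_n\to\zeta$, and $V_n\to W$ weak$^*$ in $\Lw$. The limit $u$ is in $H^1_{loc}\cap L^4$. The inequality of Lemma \ref{coerc} i) passes to the limit, so $W$ is admissible. Moreover $V_nu_n\to Wu$ weakly in $L^{4/3}$. For a test function $g$, $R_0(\zeta_n)g\to R_0(\zeta)g$ in $L^4$ by dominated convergence. Thus \eqref{ident} becomes
\[
 u=-R_0(\zeta)Wu .
\]

If $\im\zeta>0$, then $u\in L^2$ by Young's inequality and $u\in H^1$ by \eqref{cacc}. The selfadjoint operator $-\Delta+W$ would then have the nonreal eigenvalue $\zeta^2$. If $\zeta$ is real, apply \eqref{far} to $g=Wu$. The right side vanishes because $\int W|u|^2$ is real. So $u$ satisfies \eqref{rellich}, and $u=0$ by Theorem \ref{absence}. Both cases are impossible, and the first estimate is proved.

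It implies that $\|Vu\|_{6/5}\le\|V\|_{\ell^{12/7}L^{6/5}}\|u\|_{\ell^4L^\infty}\le C\|f\|_{\ell^1L^2}$. The second estimate now follows from \eqref{ident}, Lemma \ref{known} i) and Lemma \ref{coerc} ii).
\end{proof}

We now decompose the potential according to its height:
\[
 V_0=V\one_{\{|V|>1\}},\qquad V_k=V\one_{\{4^{-k}<|V|\le4^{1-k}\}},\quad k\ge1 .
\]
Then $\|V_0\|_1\le C$. For $k\ge1$, $V_k$ vanishes outside a set of measure $C8^k$. Hence
\begin{equation}\label{Vk}
 \|V_k\|_s\le C2^{k(3/s-2)},\qquad\|I|V_k|\|_\infty\le C,\qquad\|I|V_k|\|_6\le C2^{k/2}.
\end{equation}
The second bound is obtained by splitting the integral at distance $2^k$, and the third from the Hardy--Littlewood--Sobolev inequality. Thus each $V_k$ has bounded Kato norm, but these norms need not be summable. The next lemma provides the missing decay in $k$. It views a Born term as the Fourier transform of integrals over ellipsoids, as is done for example in \cite{G}.

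From now on $\varepsilon$ is fixed, $\zeta=\lambda+i\varepsilon$, and $L^s_\lambda$ refers to $\lambda\in[1/4,4]$.

\begin{lemma}\label{born}
For $k\ge1$, the kernel
\[
 \kappa_k(\lambda;x,y)=\int\frac{e^{i\zeta(|x-z|+|z-y|)}}{4\pi|z-y|}V_k(z)\,dz
\]
satisfies
\[
 \sup_x\Big(\int\|\kappa_k(\cdot\,;x,y)\|_{L^3_\lambda}^{39}\,dy\Big)^{1/39}\le C2^{-k/9}.
\]
\end{lemma}

\begin{proof}
Let $d=|x-y|>0$, $r_1=|x-z|$ and $r_2=|z-y|$. After integration in the azimuthal angle, $dz=2\pi d^{-1}r_1r_2\,dr_1dr_2$ on the region $|r_1-r_2|\le d\le r_1+r_2$. Fix $\rho>0$ and restrict to $r_2\le\rho$. Then $r_1\le d+\rho$, and for given $s=r_1+r_2$ the variable $r_2$ runs over an interval of length at most $\min(d,\rho)$. So the image of the measure $\one_{\{r_2\le\rho\}}r_2^{-1}dz$ under $z\mapsto s$ has density at most
\[
 2\pi d^{-1}(d+\rho)\min(d,\rho)\le4\pi\rho .
\]
Consequently the part of $\kappa_k$ with $r_2\le\rho$ equals $\int e^{i\lambda s}m(s)\,ds$, where $\|m\|_\infty\le C4^{-k}\rho$ and, by \eqref{Vk}, $\|m\|_1\le C$. By Plancherel's theorem its $L^2_\lambda$ norm is at most $C2^{-k}\rho^{1/2}$. The part with $r_2>\rho$ is bounded by $\|V_k\|_1/\rho\le C2^k/\rho$.

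Choosing $\rho=2^{4k/3}$ we get $\|\kappa_k\|_{L^2_\lambda}\le C2^{-k/3}$. We also have $|\kappa_k|\le I|V_k|(y)\le C$. Hence
\[
 \|\kappa_k(\cdot\,;x,y)\|_{L^3_\lambda}\le C\min\big(2^{-2k/9},\,I|V_k|(y)\big).
\]
By \eqref{Vk}, the $L^{39}$ norm of the right side is at most
\[
 C(2^{-2k/9})^{11/13}(2^{k/2})^{2/13}=C2^{-k/9}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $f$ and $h$ have norm one. Put $u=R(\zeta)f$ and $g=f-Vu$, so that $u=R_0(\zeta)g$. We write $g=\sum_{k\ge0}g_k$, with
\[
 g_0=f-V_0u,\qquad g_k=-V_ku\quad(k\ge1).
\]
Let $\tilde g$ and $\tilde g_k$ be defined in the same way from $h$. We have
\[
 \partial_\lambda\langle R(\zeta)f,h\rangle=2\zeta\langle R(\zeta)f,R(\zeta)h\rangle=\langle2\zeta R_0(\zeta)^2g,\tilde g\rangle .
\]
Since $2\zeta R_0(\zeta)^2=\partial_\zeta R_0(\zeta)$, this means that
\begin{equation}\label{deriv}
 \partial_\lambda\langle R(\zeta)f,h\rangle=\frac i{4\pi}\sum_{j,k\ge0}\langle Tg_k,\tilde g_j\rangle,\qquad Tg(x)=\int e^{i\zeta|x-z|}g(z)\,dz .
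\end{equation}
The convergence is absolute, because $\varepsilon>0$ and $g,\tilde g\in L^{6/5}$.

Let $U(x)=\|u(x)\|_{L^3_\lambda}$. Raise the second estimate in \eqref{res} to the power $p$ and integrate in $\lambda$. Since $L^p_\lambda\subset L^3_\lambda$, we get $\|U\|_{\ell^pL^\infty}\le C_p$ for $3<p\le6$. We draw two consequences. First, take $1-3/p=1/18$ and use \eqref{Vk} with $s=p'$, or $\|V_0\|_1\le C$ if $k=0$. This gives
\begin{equation}\label{loss}
 \int\|g_k(x)\|_{L^3_\lambda}\,dx\le C2^{k/18},\qquad k\ge0 .
\end{equation}
Second, take $\frac1p=\frac13-\frac1{78}$ and $\frac1q=\frac23-\frac1{78}$. By \eqref{amalg}, $V\in\ell^qL^{39/38}$. Hence the function
\[
 \|g(y)\|_{L^3_\lambda}\le C|f(y)|+|V(y)|U(y)
\]
is bounded in $L^{39/38}$.

For $k\ge1$ we have $g_k=-V_kR_0(\zeta)g$, and therefore
\[
 Tg_k(x)=-\int\kappa_k(\lambda;x,y)g(y)\,dy .
\]
H\"older's inequality in $\lambda$ and in $y$, together with Lemma \ref{born}, gives
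\begin{equation}\label{gain}
 \sup_x\|Tg_k(x)\|_{L^{3/2}_\lambda}\le C2^{-k/9}.
\end{equation}
For $k=0$ the same bound follows from \eqref{loss}.

Both \eqref{loss} and \eqref{gain} hold also for $\tilde g_k$. As $T$ is symmetric, in each term of \eqref{deriv} we may let it act on the factor with the larger index. This yields
\[
 \int_{1/4}^4|\langle Tg_k,\tilde g_j\rangle|\,d\lambda\le C\,2^{-\max(j,k)/9}\,2^{\min(j,k)/18},
\]
which is summable in $j$ and $k$.
\end{proof}

\section{Conclusion of the proofs}\label{sec.end}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity is Proposition \ref{nec}. For sufficiency, increase $A$ if necessary so that $V\in\cP_A$. Let $f,h\in\ell^1L^2$ be real, and let $m\in C_0^\infty(1/4,4)$. With $\zeta=\lambda+i\varepsilon$, the spectral theorem gives
\[
 \langle e^{it\sqrt H}m(\sqrt H)f,h\rangle=\lim_{\varepsilon\downarrow0}\frac2\pi\int e^{it\lambda}m(\lambda)\im\big(\zeta\langle R(\zeta)f,h\rangle\big)\,d\lambda .
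\]
Integrate by parts once. By Lemma \ref{lap} and Proposition \ref{key}, the result is at most $C|t|^{-1}\|f\|_{\ell^1L^2}\|h\|_{\ell^1L^2}$.

By \eqref{gauss}, $e^{-H}$ maps $L^1$ to $\ell^1L^2$. Writing $\chi(\lambda)=e^{-\lambda^2}m(\lambda)e^{-\lambda^2}$, we obtain \eqref{local} for $j=0$. The constant is uniform on $\cP_A$, so a dilation gives \eqref{local} for all $j$.

It remains to pass to the free Besov norm. Put $S_j=S(t)\varphi_j(\sqrt H)$. By \eqref{local},
\[
 \|S_j\|_{L^1\to L^\infty}\le C2^jt^{-1},\qquad\|S_jH^{-1}\|_{L^1\to L^\infty}\le C2^{-j}t^{-1}.
\]
Let $f_k=\varphi_k(\sqrt{-\Delta})f$. We can write $f_k=\gamma_k*f_k$, where $\gamma_k=2^{3k}\gamma(2^k\cdot)$ and $\gamma$ is a Schwartz function. Then
\[
 \|Vf_k\|_1\le C\|V\|_{\Lw}\|\gamma_k\|_{L^{3,1}}\|f_k\|_1\le C2^{2k}\|f_k\|_1 ,
\]
and $\|\Delta f_k\|_1$ obeys the same bound. For $h\in L^1\cap L^2$ we have
\[
 \langle S_jf_k,h\rangle=\langle-\Delta f_k+Vf_k,\,S_jH^{-1}h\rangle .
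\]
Therefore
\[
 \|S_jf_k\|_\infty\le Ct^{-1}\min(2^j,2^{2k-j})\|f_k\|_1=Ct^{-1}2^{-|j-k|}\,2^k\|f_k\|_1 .
\]
Since $\ker H=0$, we have $S(t)f=\sum_k\sum_jS_jf_k$ in $L^2$. Summing the last estimate proves \eqref{disp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sign}]
Let $W=V_-$ and $W_n=\min(W,n)$. The Duhamel series for $e^{t(\Delta+W_n)}1$ has nonnegative terms, and the $m$-th term is at most $(IW)^m1$. Hence
\begin{equation}\label{dyson}
 \int_0^te^{s\Delta}W_n\,ds\le e^{t(\Delta+W_n)}1\le\Gamma:=\sum_{m\ge0}(IW)^m1 .
\end{equation}

i) If $\|W\|_K<4\pi$, then $\Gamma$ is bounded by a geometric series, and Schur's test gives \eqref{neg} with $\theta=\|W\|_K/4\pi$.

For the general case of \eqref{neg} we use a theorem of Frazier, Nazarov and Verbitsky \cite{FNV}. Let $K_1=(4\pi|x-y|)^{-1}$, and let $K_m$ be its iterates with respect to the measure $W\,dx$. The theorem states that $\sum_{m\ge1}K_m\le K_1e^{CK_2/K_1}$, provided $IW$ has norm less than one on $L^2(W\,dx)$. This proviso is the second half of \eqref{neg}. The triangle inequality gives $K_2\le C\|W\|_KK_1$, so $\Gamma$ is again bounded.

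The semigroup of $-\Delta+V_+-W_n$ is dominated by $e^{t(\Delta+W_n)}$. It converges strongly to $e^{-tH}$, by monotone convergence of forms. Thus \eqref{dyson} gives $\|e^{-tH}\|_{L^1\to L^1}\le\|\Gamma\|_\infty$. For $v=e^{-tH}f$, Nash's inequality now yields
\[
 \frac d{dt}\|v\|_2^2\le-2(1-\theta)\|\nabla v\|_2^2\le-c\|v\|_2^{10/3}\|f\|_1^{-4/3}.
\]
So $\|v\|_2\le Ct^{-3/4}\|f\|_1$, which implies \eqref{heat}.

ii) If \eqref{disp} holds, then $V\in\cP_A$ for some $A$. Lemma \ref{coerc} i) gives the second half of \eqref{neg}. Since $V=-W$, the semigroup $e^{-tH}$ dominates $e^{t(\Delta+W_n)}$. By \eqref{gauss}, the middle term of \eqref{dyson} is therefore bounded uniformly in $t$ and $n$. Letting $t,n\to\infty$, we find that $IW$ is bounded, that is, $\|W\|_K<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strich}]
By \eqref{gauss}, the H\"ormander--Mikhlin multiplier theorem holds for $H$ \cite{DOS}. It gives $\|v\|_q^2\le C\sum_j\|\varphi_j(\sqrt H)v\|_q^2$ for $2\le q<\infty$. By this inequality and a dilation, we may assume that $f=\one_{[1/2,2]}(\sqrt H)f$. By \eqref{heat} and \eqref{local}, the localized wave group has norm $O((1+|t|)^{-1})$ from $L^1$ to $L^\infty$. The first estimate then follows from \cite{KT}.

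For the second, let $u=e^{-itH}f$ and $\nu_j=\|V\|_{L^{4/3}(Q_j)}$, so that $\nu\in\ell^{12/7}$. Define $w>0$ by $w^2=\sum_j\nu_j^{6/7}e^{-|x-j|}$ (we may assume $V\ne0$). Then $w\in\ell^4L^\infty$. By H\"older's inequality and \eqref{gauss},
\[
 \|Vu\|_{6/5}^2\le\|\nu^{4/7}\|_{\ell^3}^2\sum_j\nu_j^{6/7}\|u\|^2_{L^\infty(Q_j)}\le C\|we^Hu\|_2^2 .
\]
By Lemma \ref{lap}, $wR(\zeta)w$ is bounded on $L^2$ uniformly for $\zeta\in D$. Kato's local smoothness theorem \cite[Theorem XIII.30]{RS} then gives $\|we^Hu\|_{L^2_tL^2_x}\le C\|f\|_2$. Thus $\|Vu\|_{L^2_tL^{6/5}_x}\le C\|f\|_2$. We conclude by applying the free endpoint estimate \cite{KT} to $iu_t+\Delta u=Vu$.
\end{proof}

\begin{proof}[Proof of the claim in Remark \ref{sharp}]
Let
\[
 V=\sum_{n\ge1}n\rho_n^{-2}\one_{\{\rho_n<|x|<2\rho_n\}},
\]
where $\rho_n$ increases rapidly and $\Theta(\rho_n)\ge4n$. Let $H_n$ be the operator with potential $\rho_n^2V(\rho_n\cdot)$. On $B_2$ this potential is $n\one_{\{|x|>1\}}+W_n$, and $\|W_n\|_{6/5}\to0$ if $\rho_n$ grows fast enough.

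The normalized ground state of $-\Delta+n\one_{\{|x|>1\}}$ has eigenvalue $\mu_n\to\pi^2$. It is a multiple of $\sin(\sqrt{\mu_n}r)/r$ for $r<1$, and of $e^{-\sqrt{n-\mu_n}\,r}/r$ for $r>1$. Let $f_n$ be its product with a fixed cutoff, equal to $1$ on $B_{3/2}$ and supported in $B_2$. From these formulas, $\|f_n\|_2\to1$, the norms $\|f_n\|_\infty$ and $\|\Delta f_n\|_1$ are bounded, and $(H_n-\mu_n)f_n\to0$ in $H^{-1}$.

Since $H_n\ge-\Delta$, the spectral measures of $f_n$ concentrate at $\pi^2$. Hence, for every $t$,
\[
 \big(H_n^{-1/2}\sin(t\sqrt{H_n})f_n,\,f_n\big)\to\pi^{-1}\sin\pi t .
\]
But $f_n$ is bounded in $L^1\cap\dot B^1_{1,1}$, and \eqref{disp} is invariant under dilations. If \eqref{disp} held for $V$, we would get $|\sin\pi t|\le C/t$ for all $t>0$, which is absurd.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M. Beals and W. Strauss, \emph{$L^p$ estimates for the wave equation with a potential}, Comm. Partial Differential Equations 18 (1993).

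\bibitem{BG} M. Beceanu and M. Goldberg, \emph{Strichartz estimates and maximal operators for the wave equation in $\R^3$}, J. Funct. Anal. 266 (2014); arXiv:1212.0568.

\bibitem{BG2} M. Beceanu and M. Goldberg, \emph{Spectral multipliers and wave propagation for Hamiltonians with a scalar potential}, arXiv:2207.02987.

\bibitem{BM} J.-M. Bouclet and H. Mizutani, \emph{Uniform resolvent and Strichartz estimates for Schr\"odinger equations with critical singularities}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{BPST} N. Burq, F. Planchon, J. Stalker and A. S. Tahvildar-Zadeh, \emph{Strichartz estimates for the wave and Schr\"odinger equations with potentials of critical decay}, Indiana Univ. Math. J. 53 (2004).

\bibitem{CS} T. Coulhon and A. Sikora, \emph{Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem}, Proc. London Math. Soc. 96 (2008).

\bibitem{DGZ} P. D'Ancona, X. Gao and J. Zhang, \emph{$L^p$ bounds for wave operators with critical electromagnetic potentials}, arXiv:2609.07464.

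\bibitem{DP} P. D'Ancona and V. Pierfelice, \emph{On the wave equation with a large rough potential}, J. Funct. Anal. 227 (2005); arXiv:math/0310199.

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002).

\bibitem{D} T. Duyckaerts, \emph{A singular critical potential for the Schr\"odinger operator}, Canad. Math. Bull. 50 (2007).

\bibitem{FFFP} L. Fanelli, V. Felli, M. Fontelos and A. Primo, \emph{Time decay of scaling critical electromagnetic Schr\"odinger flows}, Comm. Math. Phys. 324 (2013).

\bibitem{FNV} M. Frazier, F. Nazarov and I. Verbitsky, \emph{Global estimates for kernels of Neumann series and Green's functions}, J. London Math. Soc. 90 (2014).

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).

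\bibitem{GV} V. Georgiev and N. Visciglia, \emph{Decay estimates for the wave equation with potential}, Comm. Partial Differential Equations 28 (2003).

\bibitem{G} M. Goldberg, \emph{Dispersive bounds for the three-dimensional Schr\"odinger equation with almost critical potentials}, Geom. Funct. Anal. 16 (2006).

\bibitem{Gu} S. Guti\'errez, \emph{Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. 328 (2004).

\bibitem{IJ} A. Ionescu and D. Jerison, \emph{On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. 13 (2003).

\bibitem{IS} A. Ionescu and W. Schlag, \emph{Agmon--Kato--Kuroda theorems for a large class of perturbations}, Duke Math. J. 131 (2006).

\bibitem{JK} D. Jerison and C. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, with an appendix by E. M. Stein, Ann. of Math. 121 (1985).

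\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KRS} C. Kenig, A. Ruiz and C. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987).

\bibitem{KoT} H. Koch and D. Tataru, \emph{Carleman estimates and absence of embedded eigenvalues}, Comm. Math. Phys. 267 (2006); arXiv:math-ph/0508052.

\bibitem{PST} F. Planchon, J. Stalker and A. S. Tahvildar-Zadeh, \emph{Dispersive estimate for the wave equation with the inverse-square potential}, Discrete Contin. Dyn. Syst. 9 (2003).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.

\bibitem{W1} T. Wolff, \emph{A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. 2 (1992).

\bibitem{W2} T. Wolff, \emph{Note on counterexamples in strong unique continuation problems}, Proc. Amer. Math. Soc. 114 (1992).

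\bibitem{Y} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan 47 (1995).

\bibitem{Z} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
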